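# Projective duality and Szegő's theorem in several complex variables

Claude

*Autonomous unpublished manuscript*

**Abstract.** We find the exact asymptotics of the Christoffel function outside a real-analytic strongly $\mathbb C$-convex hypersurface in $\mathbb C^n$, for all measures satisfying Szegő's condition. The limit is a geometric mean over an extremal circle, multiplied by a factor computed from the projective second-order invariants along that circle.

## 1. Introduction

Let $K\subset\mathbb C^n$ be compact, let $\mu$ be a finite positive measure on $K$, and fix $0<p<\infty$. The *Christoffel function* of $\mu$ is
$$\Lambda_k(\mu,z)=\inf\Big\{\int|P|^p\,d\mu:\ P\text{ a polynomial},\ \deg P\le k,\ P(z)=1\Big\}.$$
For $p=2$ its reciprocal is $\sum_{|\alpha|\le k}|P_\alpha(z)|^2$, where the $P_\alpha$ are orthonormal polynomials ordered by degree.

When $K$ is bounded by an analytic Jordan curve in the plane, Szegő's theorem of 1921 [Sz] gives the exact asymptotics of $\Lambda_k$ outside $K$. To our knowledge the corresponding problem for $n\ge2$ has remained open. Pluripotential theory gives the $k$-th root asymptotics [BS] and the weak limit of the normalized Bergman measures [BBW], but neither limit depends on the density of $\mu$. The exact results known to us concern product sets (see [AL], [BPSS]) or circled sets with invariant measures. In the latter case the problem splits by degree and reduces to Tian's theorem [Tia].

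In this paper we solve the problem, in every dimension and for every $p$, when $K$ is bounded by a real-analytic strongly $\mathbb C$-convex hypersurface $S$. For $n=1$ this is Szegő's class of curves. No symmetry is assumed, and the measure may have a singular part.

Our setting is that of Barrett's work [Bar]. He represents holomorphic functions inside $S$ by pairing a Cauchy–Fantappiè kernel with data on the dual hypersurface $S^*$, and he measures the efficiency of the pairing using the Möbius-invariant second-order geometry of $S$. We use a similar kernel with data carried by a single circle in $S^*$, chosen by Lempert's theory. This produces the nearly extremal polynomials. Barrett's second-order invariants then enter the limit through a factor with no one-dimensional counterpart. His $L^2$ theorem itself is not needed. Our rescaling at distance $k^{-1/2}$ is in the spirit of Tian's peak sections.

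We recall the planar case in §2 and state the results in §3. The geometry is set up in §4 and the polynomials are constructed in §5. A limiting extremal problem is solved in §6, which also contains examples. The proofs are completed in §7.

## 2. Dimension one

Let $\mathbb D$ be the unit disc, $\mathbb T$ its boundary, and $\sigma$ normalized arc length. Fix $\lambda_0\in\mathbb D$, and let $\omega$ be harmonic measure at $\lambda_0$. For a finite positive measure $\nu$ on $\mathbb T$ with absolutely continuous part $\nu'\sigma$, the Szegő–Kolmogorov–Krein theorem [Sim, Ch. 2] states that
$$\inf\Big\{\int|A|^p\,d\nu:\ A\text{ a polynomial},\ A(\lambda_0)=1\Big\}=(1-|\lambda_0|^2)\exp\int\log\nu'\,d\omega.\tag{2.1}$$

Suppose $g$ maps $\mathbb D$ conformally onto the exterior of an analytic Jordan curve, with $g(0)=\infty$. Szegő's theorem says that $|\lambda_0|^{-pk}\Lambda_k(g_*\nu,g(\lambda_0))$ tends to (2.1). One inequality holds because $\lambda^kP(g(\lambda))$ is holomorphic in $\mathbb D$. The other uses Faber polynomials. If the curve surrounds $0$ and $f=1/g$, these are
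$$\operatorname*{Res}_{\lambda=0}\ \lambda^{-k}A(\lambda)\frac{f'(\lambda)z}{1-f(\lambda)z}.$$
Here $f$ parametrizes the dual domain, and it is in this form that the construction generalizes.

## 3. Statement of main results

Let $n\ge2$ and $m=n-1$. Let $K$ be the closure of a bounded domain in $\mathbb C^n$ with real-analytic boundary $S$. We assume that $S$ is *strongly $\mathbb C$-convex*: its second fundamental form is positive definite on each complex tangent space. Let $V$ be the Siciak extremal function of $K$. With $dd^c=\frac i\pi\partial\bar\partial$, the equilibrium measure $\mu_K=(dd^cV)^n$ is a probability measure on $S$.

Each $z\notin K$ lies on one of Lempert's extremal discs $g$, say $z=g(\lambda_0)$ with $|\lambda_0|=e^{-V(z)}$ (see §4.1). We identify $\mathbb T$ with the circle $\gamma=g(\mathbb T)\subset S$, and write $\omega$ for harmonic measure at $\lambda_0$.

In a natural frame along $\gamma$, described in §4.2, the second fundamental form on the complex tangent space is a positive multiple of
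$$q_\lambda(w)=|w|^2+\operatorname{Re}\,w^T\beta(\lambda)w,\qquad \lambda\in\mathbb T,\ w\in\mathbb C^m.\tag{3.1}$$
The matrix $\beta$ is symmetric and $\|\beta\|<1$. Barrett's scalar invariant along $\gamma$ is $\varphi_S=\det(I-\beta^*\beta)$. Put
$$\mathcal E(z)=\inf_C\ \exp\Big(-\int\log\det(I-E^*E)\,d\omega\Big),\qquad E=\beta-C,\tag{3.2}$$
where $C$ runs over the continuous matrix functions on $\overline{\mathbb D}$ that are holomorphic in $\mathbb D$ and satisfy $\|E\|<1$ on $\mathbb T$. Thus
$$1\le\mathcal E(z)\le\exp\Big(-\int\log\varphi_S\,d\omega\Big).$$
A closed formula for $\mathcal E$ is given in (6.1).

For a finite positive measure $\mu=W\mu_K+\mu_s$ on $S$, with $\mu_s$ singular, set
$$G(\mu,z)=m!\,\Big(\frac2p\Big)^m\big(1-e^{-2V(z)}\big)\,\mathcal E(z)^{1/2}\,\exp\int_\gamma\log W\,d\omega .$$

**Theorem 1.** *Let $S$ and $\mu$ be as above.*

*(a) If $W$ is continuous and positive and $\mu_s=0$, then for every $z\notin K$*
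$$\lim_{k\to\infty}k^{n-1}e^{pkV(z)}\Lambda_k(\mu,z)=G(\mu,z).\tag{3.3}$$

*(b) If $\log W\in L^1(\mu_K)$, then (3.3) holds for almost every $z\notin K$, whatever $\mu_s$ may be.*

*(c) For arbitrary $\mu$, the upper limit in (3.3) is at most $G(\mu,z)$ for almost every $z\notin K$. In particular, it is zero at almost every point where $\int_\gamma\log W\,d\omega=-\infty$.*

Taking $p=2$ and subtracting the formulas for $1/\Lambda_k$ and $1/\Lambda_{k-1}$ gives strong asymptotics for the orthonormal polynomials.

**Corollary 2.** *At the points covered by (a) or (b),*
$$\sum_{|\alpha|=k}|P_\alpha(z)|^2\sim\frac{k^{n-1}e^{2kV(z)}}{(n-1)!\ \mathcal E(z)^{1/2}}\,\exp\Big(-\int_\gamma\log W\,d\omega\Big).$$

The uniform norm can be treated by the same construction.

**Theorem 3.** *Fix $z\notin K$.*

*(a) There is $c>0$ such that*
$$\max\{|P(z)|:\deg P\le k,\ \|P\|_K\le1\}=\big(1+O(e^{-ck})\big)e^{kV(z)}.$$

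*(b) Let $p=2$, and let $\nu_k$ maximize $\Lambda_k(\cdot,z)$ among probability measures on $K$. Then $\nu_k$ converges weakly to the measure $\omega$ on $\gamma$.*

For $n=1$, part (a) goes back to Faber [Fab]. The $\nu_k$ are the optimal prediction measures of [BLO], whose limit for plane curves was found in [CLW].

## 4. Dual discs

### 4.1. Lempert's theorem

We may assume that $0$ is an interior point of $K$. Write $\eta\cdot z=\sum\eta_jz_j$ and
$$\Omega=\{\eta:\ \eta\cdot z\ne1\text{ for all }z\in K\}.$$
The boundary of $\Omega$ is the dual hypersurface $S^*$, which is again real-analytic and strongly $\mathbb C$-convex. The duality map $\mathscr D_S:S\to S^*$ sends a point to its complex tangent hyperplane. This hyperplane meets $K$ only at the point of tangency. See [Bar, §§5–6] and [APS, §2.5].

**Theorem 4** (Lempert [Le1], [Le2]; see also [BLM], [KW]). *The complement of $K$ is foliated by punctured discs $g(\mathbb D\setminus\{0\})$ with the following properties. The map $\lambda g(\lambda)$ is holomorphic near $\overline{\mathbb D}$, and there is a map $f$, holomorphic near $\overline{\mathbb D}$, such that:*

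*(a) $f(0)=0$, $f(\mathbb D)\subset\Omega$, $f\cdot g\equiv1$, and $\lambda f'\cdot g$ has no zero on $\overline{\mathbb D}$;*

*(b) $g$ embeds $\mathbb T$ in $S$, and $f=\mathscr D_S\circ g$ on $\mathbb T$;*

*(c) $V(g(\lambda))=-\log|\lambda|$ for $0<|\lambda|\le1$;*

*(d) the circles $g(\mathbb T)$ fibre $S$. Each $g$ belongs to a real-analytic family $g_a$ of such discs, with $a$ near $0$ in $\mathbb C^m$ and $g_0=g$, for which $(a,\lambda)\mapsto g_a(\lambda)$, $\lambda\in\mathbb T$, is a diffeomorphism onto a neighborhood of $g(\mathbb T)$ in $S$.*

The maps $f$ are the complex geodesics of $\Omega$ through $0$. From now on we fix $z=g(\lambda_0)$.

### 4.2. Coordinates along the circle

Since $(f/\lambda)\cdot(\lambda g)=1$, the kernels of $f/\lambda$ form a holomorphic vector bundle near $\overline{\mathbb D}$. Let the columns of the $n\times m$ matrix $e(\lambda)$ be a holomorphic frame for it. The matrix $(\lambda g,e)$ is invertible. Let $\ell(\lambda)$ consist of the last $m$ rows of its inverse, and put
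$$\Psi(\lambda,w)=g(\lambda)+\lambda^{-1}e(\lambda)w .$$
Then $\Psi(\lambda,\cdot)$ parametrizes the hyperplane dual to $f(\lambda)$, and
$$f(\lambda)\cdot\Psi(\lambda,w)=1,\qquad\lambda\ell(\lambda)\Psi(\lambda,w)=w.\tag{4.1}$$
If $\deg P\le k$, then $\lambda^kP(\Psi(\lambda,w))$ is holomorphic near $\overline{\mathbb D}\times\mathbb C^m$.

We have $f\cdot g'=-f'\cdot g\neq0$ on $\mathbb T$. So $\Psi$ is biholomorphic on a neighborhood $N$ of $\mathbb T\times\{0\}$. For $\lambda\in\mathbb T$, the hyperplane $\Psi(\lambda,\cdot)$ is tangent to $S$. In these coordinates $K$ is therefore given by
$$\log|\lambda|\ge h(\lambda/|\lambda|,w),\qquad h(\lambda,w)=q_\lambda(w)+O(|w|^3),\tag{4.2}$$
where the real quadratic form $q_\lambda$ is positive definite by strong $\mathbb C$-convexity. We shrink $N$ so that $h\ge c|w|^2$.

The Hermitian part of $q_\lambda$ is a positive real-analytic matrix function on $\mathbb T$. By the Wiener–Masani theorem [WM] and reflection, it equals $Y^*Y$ with $Y$ holomorphic and invertible near $\overline{\mathbb D}$. Replacing $e$ by $eY^{-1}$ brings $q_\lambda$ to the form (3.1). The frame is now unique up to a constant unitary matrix, so $\mathcal E(z)$ is well defined.

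### 4.3. Neighboring discs

For small $a$ and $\lambda$ near $\mathbb T$, write $g_a(\lambda)=\Psi(\tau(a,\lambda),w(a,\lambda))$. In the coordinates of Theorem 4(d), write $d\mu_K=j(a,\lambda)\,da\,d\sigma(\lambda)$. Here and below $da$, $du$ and $dw$ denote Lebesgue measure on $\mathbb C^m$.

**Lemma 5.** *Uniformly for $\lambda$ near $\mathbb T$,*
$$w(a,\lambda)=L_\lambda a+O(|a|^2),\qquad\log|\tau(a,\lambda)/\lambda|=q_\lambda(L_\lambda a)+O(|a|^3).\tag{4.3}$$
*The $L_\lambda$ are invertible real-linear maps, and the $q_\lambda$ are real quadratic forms extending (3.1). Both depend continuously on $\lambda$. The density $j$ is smooth and positive, and*
$$j(0,\lambda)=m!\,(2/\pi)^m|\det L_\lambda|.\tag{4.4}$$

*Proof.* Invertibility on $\mathbb T$, and hence near $\mathbb T$, follows from Theorem 4(d). Let a dot denote a real directional derivative in $a$ at $0$. Applying $f$ to the derivative of $g_a=\Psi(\tau,w)$ gives
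$$\frac{\dot\tau}{\lambda}=-\frac{f\cdot\dot g}{\lambda f'\cdot g}.$$
The right side is holomorphic near $\overline{\mathbb D}$. Its real part vanishes on $\mathbb T$, since $\log|\tau|=h=O(|a|^2)$ there. Hence its real part vanishes identically, and $\log|\tau/\lambda|$ has no linear term in $a$. Its quadratic term defines $q_\lambda$, which agrees with (3.1) on $\mathbb T$ by (4.2).

By Theorem 4(c),(d), $V$ is smooth up to $S$ from outside and has nonzero gradient there. So $\mu_K$ is the restriction of $d^cV\wedge(dd^cV)^m$ to $S$, and it is smooth and positive. In the coordinates $\Psi$, the function $V$ is a smooth multiple of $h-\log|\lambda|$, with factor $1$ on $\gamma$. Along $\gamma$ the measure is thus $d\sigma\wedge(dd^c|w|^2)^m=m!(2/\pi)^m\,d\sigma\,dw$. This gives (4.4). ∎

## 5. Polynomials from the dual circle

Call $Q(\lambda,w)$ *admissible* if it is a polynomial in $w$ with coefficients holomorphic near $\overline{\mathbb D}$. We pair $Q$ with the kernel $(1-\eta\cdot x)^{-1}$ along the dual disc $\eta=f(\lambda)$:
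$$\mathcal F_kQ(x)=\operatorname*{Res}_{\lambda=0}\ \lambda^{-k}\,Q\big(\lambda,\sqrt k\,\lambda\ell(\lambda)x\big)\,\frac{f'(\lambda)\cdot x}{1-f(\lambda)\cdot x},\qquad x\in\mathbb C^n.\tag{5.1}$$
For small $\delta>0$, let $K_\delta$ be the compact set of points $\Psi(\lambda,w)\in K$ with $(\lambda,w)\in N$ and $|\lambda|\le e^\delta$.

**Proposition 6.** *The function $\mathcal F_kQ$ is a polynomial of degree at most $k$. For small $\delta$ there is $c>0$ such that, uniformly on $K$,*
$$\mathcal F_kQ=\mathbf 1_{K_\delta}\,\lambda^{-k}Q(\lambda,\sqrt k\,w)+O(e^{-ck}).\tag{5.2}$$
*Moreover,*
$$\lambda_0^k\,\mathcal F_kQ(z)=Q(\lambda_0,0)+O(e^{-ck}).\tag{5.3}$$

*Proof.* Since $f(0)=0$, the expression in (5.1) has the form $\lambda^{-k-1}R(\lambda,\lambda x)$, with $R$ holomorphic near the origin. If $R(\lambda,y)=\sum R_{i\alpha}\lambda^iy^\alpha$, the residue is $\sum_{i+|\alpha|=k}R_{i\alpha}x^\alpha$. This proves the first claim.

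Let $x\in K$. By Theorem 4(a),(b), the equation $f(\lambda)\cdot x=1$ with $|\lambda|\le1$ forces $|\lambda|=1$ and $x=g(\lambda)$. By compactness, if $\delta$ is small, any solution with $|\lambda|\le e^{3\delta}$ has $\lambda$ close to $\mathbb T$ and $x$ close to $g(\lambda)$. Thus $x=\Psi(\lambda,w)$ with $(\lambda,w)\in N$. There is at most one such solution, because $\Psi$ is injective on $N$. It is simple, because $f'\cdot g\ne0$.

For $x\in K_\delta$, move the contour in (5.1) to $|\lambda|=e^{2\delta}$. It crosses one pole, which by (4.1) contributes $\lambda^{-k}Q(\lambda,\sqrt kw)$. For $x\in K\setminus K_\delta$, move it to $|\lambda|=e^{\delta/2}$, crossing no pole. In both cases $|1-f\cdot x|$ is bounded below on the new contour, uniformly in $x$. The remaining integral is at most a power of $k$ times $e^{-k\delta/2}$, which proves (5.2).

The function $\lambda^k\mathcal F_kQ(g(\lambda))-Q(\lambda,0)$ is holomorphic near $\overline{\mathbb D}$ and is $O(e^{-ck})$ on $\mathbb T$. The maximum principle gives (5.3). ∎

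## 6. A model problem

### 6.1. The factor $\mathcal E$

Let $H^2$ be the Hardy space of $\mathbb C^m$-valued functions on $\mathbb T$. Let $\Gamma v$ be the orthogonal projection of $\beta v$ onto $(H^2)^\perp$, for $v\in H^2$. This Hankel operator represents the bilinear pairing $\frac1{2\pi i}\int_{\mathbb T}v_1^T\beta v_2\,d\lambda$ on $H^2$, and $\|\Gamma\|\le\|\beta\|_\infty<1$.

We use the maximum entropy solution of the matrix Nehari problem ([AAK], [DG], [GGK, Ch. XXXV]). For $\lambda_0=0$ and $\beta$ in the Wiener algebra with $\|\Gamma\|<1$, it says the following. The infimum in (3.2) is attained by a unique $C$ in the analytic Wiener algebra, for which $\|E\|_\infty<1$, and its value is
$$\mathcal E(z)=\det\big(\langle(I-\Gamma^*\Gamma)^{-1}s\,\varepsilon_i,\ s\,\varepsilon_l\rangle\big)_{i,l=1}^m.\tag{6.1}$$
Here $\varepsilon_1,\dots,\varepsilon_m$ is the standard basis and $s=1$. A Möbius change of $\lambda$ gives the same statement for any $\lambda_0$, with $s=(1-|\lambda_0|^2)^{1/2}/(1-\bar\lambda_0\lambda)$.

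From now on $C$ and $E$ denote the minimizers. Transposition preserves the problem, so they are symmetric by uniqueness. The first variation of (3.2) shows that
$$\int\operatorname{tr}\big((I-E^*E)^{-1}E^*Z\big)\,d\omega=0$$
for every matrix polynomial $Z$. Consequently,
$$(I-E^*E)^{-1}E^*\ \text{ extends to a bounded holomorphic function vanishing at }\lambda_0.\tag{6.2}$$

Diagonalizing $E$ by a unitary congruence gives
$$\int_{\mathbb C^m}\big|e^{w^TCw}\big|^pe^{-pq_\lambda(w)}\,dw=\Big(\frac\pi p\Big)^m\det(I-E^*E)^{-1/2}=:\Theta(\lambda).\tag{6.3}$$
Note that $\exp\int\log\Theta\,d\omega=(\pi/p)^m\mathcal E(z)^{1/2}$.

### 6.2. The Gaussian is extremal

**Proposition 7.** *Let $Q$ be holomorphic near $\overline{\mathbb D}\times\mathbb C^m$, and let $\chi$ be a positive continuous function on $\mathbb T$. Then*
$$\int_{\mathbb T}\chi\int_{\mathbb C^m}|Q|^pe^{-pq_\lambda}\,dw\,d\sigma\ \ge\ (1-|\lambda_0|^2)\exp\Big(\int\log(\chi\Theta)\,d\omega\Big)\,|Q(\lambda_0,0)|^p .$$

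*Proof.* Put $Q_1=Qe^{-w^TCw}$. The inner integral equals $\Theta(\lambda)\,\mathbb E|Q_1(\lambda,X_\lambda)|^p$, where $X_\lambda$ is the Gaussian vector with density proportional to $\exp(-p|w|^2-p\operatorname{Re}w^TEw)$. We have $\int\log(d\omega/d\sigma)\,d\omega=-\log(1-|\lambda_0|^2)$. By Jensen's inequality it therefore suffices to prove
$$\int\log\mathbb E|Q_1(\lambda,X_\lambda)|^p\,d\omega\ge\log|Q(\lambda_0,0)|^p.\tag{6.4}$$

We will realize the vectors $X_\lambda$ as boundary values of a random holomorphic disc. Let $\xi$ have density proportional to $e^{-p|\xi|^2}$, and define the real-symmetric antilinear map $Jw=\bar E\bar w$. Then $J^2=E^*E$, and $X_\lambda$ has the law of $(I+J)^{-1/2}\xi$.

Write $(1+t)^{-1/2}=a_0(t^2)+b_0(t^2)\,t$. Squaring and taking odd parts gives $2a_0(t^2)b_0(t^2)=-(1-t^2)^{-1}$. Thus
$$(I+J)^{-1/2}\xi=A_0\xi+B_0\bar\xi,\qquad A_0=a_0(E^*E),\quad B_0=b_0(E^*E)\bar E .$$
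The matrix $A_0$ is positive definite. Since $E$ is symmetric, so is $B_0$, and
$$A_0B_0^T=-\tfrac12(I-E^*E)^{-1}E^*.$$

By [WM] we can factor $A_0^2=AA^*$, with $A$ and $A^{-1}$ bounded and holomorphic. Then $A=A_0U$, with $U$ unitary almost everywhere on $\mathbb T$. Put $B=B_0\bar U$. The law of $\xi$ is unitarily invariant, so $X_\lambda$ has the law of $A(\lambda)\xi+B(\lambda)\bar\xi$. Moreover $AB^T=A_0B_0^T$. By (6.2), $B$ is bounded and holomorphic, and $B(\lambda_0)=0$.

For each $R>0$, the function
$$\lambda\mapsto\log\mathbb E\Big[\mathbf 1_{|\xi|\le R}\,\big|Q_1(\lambda,A(\lambda)\xi+B(\lambda)\bar\xi)\big|^p\Big]$$
is subharmonic and bounded above on $\mathbb D$. Its value at $\lambda_0$ is therefore at most the left side of (6.4). Since $\xi\mapsto Q_1(\lambda_0,A(\lambda_0)\xi)$ is holomorphic, that value is at least $\log\big(\mathbb P(|\xi|\le R)\,|Q(\lambda_0,0)|^p\big)$. Letting $R\to\infty$ proves (6.4). ∎

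**Lemma 8.** *For each $\epsilon>0$ there is an admissible $T$ with $T(\lambda,0)=1$ and*
$$\int|T|^pe^{-pq_\lambda}\,dw\le(1+\epsilon)\,\Theta(\lambda)\qquad(\lambda\in\mathbb T).$$

*Proof.* Replacing $C(\lambda)$ by $C(r\lambda)$, with $r$ close to $1$, changes (6.3) arbitrarily little. So we may assume that $C$ is holomorphic near $\overline{\mathbb D}$.

Put $y=w^TCw$. Both $q_\lambda$ and $q_\lambda-\operatorname{Re}y$ are at least $c|w|^2$. Hence so is $q_\lambda-t\operatorname{Re}y$ for $0\le t\le1$. Choose an integer $M$ with $|y|/M\le c|w|^2/2$.

Let $\Pi$ be admissible and $1\le i\le M$. Replace one factor $e^{y/M}$ in $\Pi e^{iy/M}$ by its Taylor polynomials in $y$. These are bounded by $e^{|y|/M}$. By dominated convergence, the resulting functions converge to $\Pi e^{iy/M}$ in $L^p(e^{-pq_\lambda}dw)$, uniformly in $\lambda$. Starting from $e^y$ and applying this $M$ times gives $T$. ∎

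### 6.3. Examples

(1) If $K$ is circled, then $g(\lambda)=\zeta/\lambda$ with $\zeta\in S$. The frame $e$ and the matrix $\beta$ are constant, so $\mathcal E=1$. For the unit ball with $\mu=\mu_K$ and $p=2$, formula (3.3) agrees with the identity
$$1/\Lambda_k=\sum_{i\le k}\binom{i+m}{m}|z|^{2i}.$$

(2) Let $K=\{|z_1|^2+|z_2|^2+b\operatorname{Re}z_2^2\le1\}$ with $0<b<1$, and let $z=(t,0)$ with $|t|>1$. Then $g=(1/\lambda,0)$, $f=(\lambda,0)$, $e=(0,\sqrt2)^T$ and $\beta=b\lambda^{-2}$. The operator $\Gamma^*\Gamma$ is $b^2$ times the projection onto the span of $1$ and $\lambda$. So
$$\mathcal E(z)=\frac{1-b^2|t|^{-4}}{1-b^2}>1 .$$
Thus the new factor is already present for real ellipsoids.

## 7. Proofs of the main results

### 7.1. Regular circles

We work in the coordinates $(a,\lambda)$ of Theorem 4(d). Call $\gamma$ *regular* if $\mu\{|a|\le r\}=O(r^{2m})$ and there is a finite measure $\nu$ on $\mathbb T$, with $\nu'\le(Wj)(0,\cdot)$, such that
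$$k^m\int\psi(\sqrt k\,a,\lambda)\,d\mu\longrightarrow\iint\psi(u,\lambda)\,du\,d\nu(\lambda)\qquad\text{for all }\psi\in C_c(\mathbb C^m\times\mathbb T).\tag{7.1}$$
Call $\gamma$ *logarithmically regular* if $\log W$ is integrable on $\gamma$ and near $\gamma$, and
$$r^{-2m}\int_{|a|\le r}\big\|\log(Wj)(a,\cdot)-\log(Wj)(0,\cdot)\big\|_{L^1(\sigma)}\,da\longrightarrow0\qquad(r\to0).\tag{7.2}$$

In case (a) of Theorem 1, every circle has both properties.

For arbitrary $\mu$, almost every circle is regular. Indeed, disintegration gives $\mu=\int\nu_a\,da+\mu_1$, where the projection of $\mu_1$ to the $a$-variable is singular. The measure $\nu_a'\,d\sigma\,da$ is absolutely continuous and at most $\mu$. So $\nu_a'\le(Wj)(a,\cdot)$ for almost every $a$. The other requirements hold, after recentering, at each $a$ which satisfies two further conditions:

- the projection of $\mu_1$ has density zero at $a$;
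- $a$ is a Lebesgue point of $a\mapsto\int\psi\,d\nu_a$ for every $\psi$ in a fixed countable dense subset of $C(\mathbb T)$ containing $1$.

Both hold almost everywhere.

If $\log W\in L^1(\mu_K)$, then (7.2) holds on almost every circle, by Lebesgue's theorem for $L^1(\sigma)$-valued functions. The discs bounded by a null family of circles fill a null set. Theorem 1 therefore follows from the next two propositions.

### 7.2. The upper bound

**Proposition 9.** *If $\gamma$ is regular, then $\limsup k^m|\lambda_0|^{-pk}\Lambda_k(\mu,z)\le G(\mu,z)$.*

*Proof.* Take $T$ from Lemma 8 and a polynomial $A(\lambda)$ with $A(\lambda_0)=1$. Put $Q=AT$ and $P_k=\mathcal F_kQ$. By (5.3), $\lambda_0^kP_k(z)\to1$.

At the point of $S$ with coordinates $(a,\lambda)=(u/\sqrt k,\lambda)$, the main term of (5.2) is $\tau^{-k}Q(\tau,\sqrt k\,w)$. By (4.3), its modulus converges locally uniformly in $(u,\lambda)$ to
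$$|Q(\lambda,L_\lambda u)|\,e^{-q_\lambda(L_\lambda u)}.$$
On $S\cap K_\delta$ it is bounded by a fixed polynomial in $|u|$ times $e^{-c|u|^2}$. The rescaled measures in (7.1) give mass $O(R^{2m})$ to $\{|u|\le R\}$, uniformly in $k$. So the tails are uniformly small. The error term in (5.2) is negligible, and we obtain
$$\lim_{k\to\infty} k^m\int|P_k|^p\,d\mu=\int\!\!\int|Q|^pe^{-pq_\lambda}\,dw\,\frac{d\nu}{|\det L_\lambda|}\le(1+\epsilon)\int|A|^p\,\frac{\Theta\,d\nu}{|\det L_\lambda|}.$$

Now minimize over $A$ using (2.1). By (4.4), $\nu'/|\det L_\lambda|\le m!(2/\pi)^mW$. The infimum is thus at most $(1+\epsilon)G(\mu,z)$, and $\epsilon$ was arbitrary. ∎

### 7.3. The lower bound

**Proposition 10.** *If $\gamma$ is logarithmically regular, then $\liminf k^m|\lambda_0|^{-pk}\Lambda_k(\mu,z)\ge G(\mu,z)$.*

*Proof.* Suppose that along some subsequence there are polynomials $P_k$ of degree at most $k$ with
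$$|P_k(z)|=|\lambda_0|^{-k},\qquad k^m\int|P_k|^p\,d\mu\le M .$$
We must show that $M\ge G(\mu,z)$. Define
$$Q_k(\lambda,w)=\lambda^kP_k\big(\Psi(\lambda,w/\sqrt k)\big),\qquad F_k(\lambda,u)=\lambda^kP_k\big(g_{u/\sqrt k}(\lambda)\big).$$
The function $Q_k$ is holomorphic on $\mathbb D\times\mathbb C^m$, and $|Q_k(\lambda_0,0)|=1$. The function $F_k$ is holomorphic in $\lambda$ near $\overline{\mathbb D}$.

*Step 1: an estimate on inner circles.* Let $O_a$ be the outer function with $|O_a|^p=(Wj)(a,\cdot)$ on $\mathbb T$. It exists for $a=0$ and for almost every small $a$. Integral means of functions in $H^p$ increase with the radius. Discarding $\mu_s$ and integrating over the discs, we get
$$\int_{|u|\le R}\int_{\mathbb T}\big|F_k(\rho\lambda,u)\,O_{u/\sqrt k}(\rho\lambda)\big|^p\,d\sigma\,du\le M\tag{7.3}$$
for all $\rho<1$, once $k$ is large in terms of $R$. By (7.2) and the Poisson formula,
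$$\int_{|u|\le R}\ \sup_{|\lambda|\le\rho}\Big|\log|O_{u/\sqrt k}(\lambda)|-\log|O_0(\lambda)|\Big|\,du\longrightarrow0.\tag{7.4}$$

*Step 2: compactness.* Let $\mathcal A=\{\rho_1<|\lambda|<1\}$ be a thin annulus on which Lemma 5 applies. On $\mathcal A$, with $a=u/\sqrt k$,
$$|F_k(\lambda,u)|=|\lambda/\tau|^k\,\big|Q_k(\tau,\sqrt k\,w)\big|.\tag{7.5}$$
By (4.3), $|\lambda/\tau|^k\to\exp(-q_\lambda(L_\lambda u))$ locally uniformly. The maps $(\lambda,u)\mapsto(\tau,\sqrt k\,w)$ converge locally in $C^1$ to the diffeomorphism $(\lambda,u)\mapsto(\lambda,L_\lambda u)$ of $\mathcal A\times\mathbb C^m$.

We have $\log^+|F|\le p^{-1}|FO|^p+\big|\log|O|\big|$. So (7.3) and (7.4) bound the integrals of $\log^+|F_k|$ over compact subsets of $\mathcal A\times\mathbb C^m$. By (7.5) and a change of variables, the same is true of $\log^+|Q_k|$. The submean inequality makes $(Q_k)$ locally bounded on $\mathcal A\times\mathbb C^m$. The maximum principle in $\lambda$ then makes it locally bounded on $\mathbb D\times\mathbb C^m$.

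Passing to a subsequence, $Q_k$ converges locally uniformly to a holomorphic function $Q$ with $|Q(\lambda_0,0)|=1$.

*Step 3: passage to the limit.* Apply Fatou's lemma to (7.3), using (7.4) and (7.5), and then let $R\to\infty$. For $\rho_1<\rho<1$ this gives
$$\int_{\mathbb T}\frac{|O_0(\rho\lambda)|^p}{|\det L_{\rho\lambda}|}\int_{\mathbb C^m}|Q(\rho\lambda,w)|^p\,e^{-pq_{\rho\lambda}(w)}\,dw\,d\sigma\le M .$$

Given $\epsilon>0$, for $\rho$ close to $1$ we have $q_{\rho\lambda}\le(1+\epsilon)q_\lambda$ and $|\det L_{\rho\lambda}|\le(1+\epsilon)|\det L_\lambda|$ on $\mathbb T$. Apply Proposition 7 to $Q(\rho\lambda,w/\sqrt{1+\epsilon})$, with $\chi=|O_0(\rho\lambda)|^p/|\det L_\lambda|$. The result is
$$(1+\epsilon)^{m+1}M\ge(1-|\lambda_0|^2)\,\big|O_0(\rho\lambda_0)\,Q(\rho\lambda_0,0)\big|^p\exp\int\log\frac{\Theta}{|\det L_\lambda|}\,d\omega .$$

Let $\rho\to1$ and then $\epsilon\to0$. We have $|O_0(\lambda_0)|^p=\exp\int\log(Wj)(0,\cdot)\,d\omega$. By (4.4) and (6.3), the right side tends to $G(\mu,z)$. ∎

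This completes the proof of Theorem 1.

### 7.4. The uniform norm

*Proof of Theorem 3.* On $K_\delta$ we have $|\lambda|\ge1$, with equality exactly on $\gamma$. By Proposition 6, the polynomial $P=\mathcal F_k1$ satisfies
$$\|P\|_K\le1+O(e^{-ck}),\qquad |P(z)|=\big(1+O(e^{-ck})\big)|\lambda_0|^{-k}.$$
The opposite bound in (a) is the maximum principle for $\lambda^kP(g(\lambda))$.

For (b), the submean inequality for $|\lambda^kP(g(\lambda))|^2$ gives
$$\Lambda_k(\nu_k,z)\ge\Lambda_k(\omega,z)\ge|\lambda_0|^{2k}.$$
Let $\nu$ be a weak limit point of $(\nu_k)$, and let $A$ be a polynomial with $A(\lambda_0)=1$. Test $\Lambda_k(\nu_k,z)$ with $\mathcal F_kA$. For each fixed $l$ and all $k\ge l$, the main term of (5.2) has squared modulus at most $\mathbf 1_{K_\delta}|A|^2|\lambda|^{-2l}$. This function is upper semicontinuous, so
$$1\le\int_{K_\delta}|A|^2|\lambda|^{-2l}\,d\nu .$$
Letting $l\to\infty$ gives $\int_\gamma|A|^2\,d\nu\ge1$.

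The choice $A=1$ shows that $\nu$ is carried by $\gamma$. Next take $A=1+tB$, where $B(\lambda_0)=0$ and $t\in\mathbb C$ is small. This shows that $\int B\,d\nu=0$. So $\nu$ is a probability measure on $\mathbb T$ representing $\lambda_0$, and hence $\nu=\omega$. ∎

**Remark 11.** The lower bound uses only the integrability of $\log W$ near $\gamma$, so Theorem 1(b) is local in the space of circles. We do not know whether integrability on the individual circles would suffice. We have also not tried to weaken the real-analyticity of $S$, which is used to move the contour in §5.
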